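# The smoothing components of a cusp singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smoothing components of a cusp singularity. Each deformation type of anticanonical pair $(Y,D)$, with $D$ the dual cycle, contributes exactly $|H_1(Y\setminus D,\mathbb Z)|$ components. A finite group of automorphisms of the cusp permutes them transitively. The normalisation of each is Looijenga's semitoric germ attached to the generic nef cone of $(Y,D)$. The classification was known in multiplicity at most five and conjectured in general.

## 1. Introduction

Doi and Yotsutani [DY] proved that a $d$-semistable simple normal crossing surface with trivial canonical bundle has a differential-geometric smoothing, even if it has triple points and non-Kähler components. The basic surfaces with both features contain an Inoue–Hirzebruch surface, and they are semistable models of smoothings of cusp singularities [FM, Ni]. Behind the existence problem lies a classification problem: what are all the smoothings? We solve it for cusps.

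A *cusp* is a normal surface germ $X$ whose minimal resolution has as exceptional set a cycle $C$ of rational curves. This resolution embeds in an Inoue–Hirzebruch surface $V$, which contains a second, *dual* cycle $D=D_1+\dots+D_m$. Let $\bar V$ be $V$ with $C$ contracted. We assume $m\ge3$, so that $m$ is the multiplicity of $X$. The cases $m\le2$ are treated in [L81].

Looijenga [L81] showed that the semi-universal deformation of $X$ extends to a deformation of $(\bar V,D)$. Its smooth fibres are *Looijenga pairs* $(Y,D)$: rational surfaces with $D$ as an anticanonical cycle. Each smoothing component of $\operatorname{Def}(X)$ therefore has a *type*, the deformation type of this pair. The components of $D$ are always labelled.

### Previous results

- For $m\le5$ there is one smoothing component, and Looijenga [L81] described it by a period map.
- Gross, Hacking and Keel [GHK1] proved Looijenga's conjecture that $X$ is smoothable whenever a pair $(Y,D)$ exists. Engel [En] gave a second proof, using the criterion of Friedman and Miranda [FM].
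- Engel and Friedman [EF] proved that every type occurs, which gives a lower bound for the number of components. They noted that a type can occur more than once, and expected all components of one type to be essentially isomorphic.
- It is conjectured that smoothing components, up to isomorphism, correspond bijectively to types, and that each is given by Looijenga's semitoric construction [L03]. See Hacking–Keating [HK] and J. Li [Li], who proved the cone theorem which that construction requires.
- Park and Shin [PS] recently classified, up to automorphisms, the $\mathbb Q$-Gorenstein smoothing components of quotient-cusps with reduced fundamental cycle. Those singularities are rational.

### New results

Write $X$ minus its singular point as a germ of $\mathbb H^2/(N\rtimes\langle\eta\rangle)$, where $N$ is a lattice and $\eta$ is hyperbolic. Let $G$ be the finite group of points of the torus $N\otimes\mathbb C^*$ fixed by $\eta$. It acts on $V$, preserving every component of $C$ and of $D$.

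**Theorem A.** *For every Looijenga pair $(Y,D)$ whose boundary is the dual cycle of $X$, the cusp $X$ has exactly $|H_1(Y\setminus D,\mathbb Z)|$ smoothing components of type $(Y,D)$. The group $G$ permutes them transitively. In particular, the smoothing components modulo $G$ correspond bijectively to the deformation types.*

Let $D^\perp\subset H^2(Y,\mathbb Z)$ be the orthogonal complement of the $D_j$. Let $\operatorname{Adm}$ be the group of isometries of $H^2(Y,\mathbb Z)$ that fix each $D_j$ and preserve the generic ample cone. Put $\Gamma=D^\perp\rtimes\operatorname{Adm}$. An *exceptional class* is the class of a $(-1)$-curve on some deformation of the surface $Y$. Define
$$\mathcal T_R=\{x+iy\in D^\perp\otimes\mathbb C:\ y\text{ is in the positive cone, and } y\cdot e>R\text{ for all exceptional classes }e\}.$$
Thus $\mathcal T_0$ is the tube over the interior of the generic nef cone in $D^\perp\otimes\mathbb R$.

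**Theorem B.** *Let $\tilde S$ be the normalisation of a smoothing component of type $(Y,D)$. Let $\tilde S^f$ be the locus where the fibre has at most rational double points. Then the germ of $\tilde S^f$ at $0$ is isomorphic to the germ of $\mathcal T_R/\Gamma$ as $R\to\infty$, and*
$$\mathcal O_{\tilde S,0}\cong\varinjlim_R\ \{\text{bounded $\Gamma$-invariant holomorphic functions on }\mathcal T_R\}.$$

This is the local ring of Looijenga's semitoric compactification at its point stratum. Theorem B therefore proves the conjectured description for the normalised components. We do not address whether the components are already normal.

Here are three consequences.

1. Every configuration of rational double points found in [EF, Theorem 0.9] on some component of a given type occurs on every component of that type. This was conjectured in [EF].
2. Contracting both cycles of $V$ gives a surface with trivial dualising sheaf. Its deformation space is the product of those of its two cusps [L81], so its smoothing components are now classified.
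3. We do not use [GHK1], [En] or [EF], so we obtain a new proof of Looijenga's smoothability conjecture.

**Example.** Take the toric surface with rays $\pm(1,0),\pm(1,1),\pm(1,2),\pm(1,3),\pm(0,1)$. Blow up a general point on each of the four divisors $\pm(1,0),\pm(1,3)$. The boundary is dual to the cusp $(7,7)$, and $H_1(Y\setminus D)=\mathbb Z/3$. This type contributes exactly three components.

### Method

We present $X$ as a genus one fibration over a disc with $m$ disjoint sections. Its Weierstrass model has a hypersurface cusp $T_{2,3,r}$, whose deformations Looijenga understood. Smoothing $X$ then amounts to smoothing the Weierstrass model while keeping the sections disjoint.

An Abel-type formula recovers the sections from periods, and a height formula makes disjointness a numerical condition. The moduli space of pointed genus one curves of Lekili and Polishchuk is *affine*. The maximum principle therefore turns convergence over the boundary circle into convergence to the cusp.

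The link between cusps and degenerating elliptic curves appears in Stevens [St]. Genus one fibrations are also central to [HK].

## 2. Notation and quoted results

Number $D$ cyclically so that $D_m^2\le-3$. The direction is fixed in §5. Put
$$\kappa_j=\sum_{i\le j}(-D_i^2-2),\qquad k=\kappa_m=-D^2,\qquad n=k+9 .$$
Thus $0=\kappa_0\le\dots\le\kappa_{m-1}<k$. The cycle $C=C_0+\dots+C_{k-1}$ is obtained from a Kodaira fibre $I_k$ by blowing up one smooth point on $C_{\kappa_j}$ for each $0\le j<m$; see (5.1). Representatives of germs are shrunk without comment.

### 2.1. Deformations

**(F1)** The semi-universal deformation of an isolated singularity is *versal* in the relative sense: a classifying map given over a closed subgerm of the base extends to the whole base [GLS, II.1]. A smoothing over an irreducible base determines a smoothing component, independently of the classifying map (see [PS, Lemma 2.1]).

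**(F2)** A cusp is determined by its cycle [La]. No non-central fibre of a semi-universal deformation has a singularity isomorphic to the central one [HM]. Hence a flat family of cusps with constant cycle over a manifold is locally trivial. Composing local trivialisations along a path gives an isomorphism between the end fibres, which we call a *transport isomorphism*.

**(F3)** Every smoothing component of $X$ has dimension $n+1-m$ [Wa, L81].

**(F4)** Consider reduced connected projective curves of arithmetic genus one, with distinct smooth points $p_0,\dots,p_{m-1}$ and a nonzero section of the dualising sheaf. Require that $h^0(\mathcal O(p_j))=1$ for all $j$ and that $\sum p_j$ is ample. These data have a fine moduli space $U$, which is an affine scheme of finite type [LP, Theorem A]. Curves have no local-to-global obstructions, so the universal curve is versal for the singularities of each fibre.

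### 2.2. Lattices

Let $I=\mathbb Zh\oplus\mathbb Ze_1\oplus\dots\oplus\mathbb Ze_n$ be the Picard lattice of $\mathbb P^2$ blown up in $n$ points. Put $K=-3h+\sum e_i$ and $\Lambda=K^\perp$. Then $K^2=-k$, and $\Lambda$ has signature $(1,n-1)$. Orthogonal projection identifies $I/\mathbb ZK$ with $\Lambda^*\subset\Lambda_{\mathbb Q}$. Let $W$ be the Weyl group with simple roots $h-e_1-e_2-e_3$ and $e_i-e_{i+1}$.

**(F5)** A *marking* of a rational surface $Y$ with $K_Y^2=-k$ is an isometry $H^2(Y,\mathbb Z)\to I$ obtained by deforming $Y$ to a blow-up of $\mathbb P^2$. The markings form one $W$-orbit, and the exceptional classes form the orbit $We_n$. For a Looijenga pair, $\operatorname{Adm}$ is the stabiliser of $(D_1,\dots,D_m)$ in $W$. By the Torelli theorem, the $W$-orbit of this tuple determines the deformation type. See [L81, Ch. I] and [GHK2].

Let $\Pi\subset\Lambda_{\mathbb R}$ be the rational polyhedral cone on which the simple roots and $e_n$ are nonnegative. The fundamental weights are $h$, $h-e_1$, $2h-e_1-e_2$, and $e_i+\dots+e_n$ for $4\le i\le n$. On $\Pi$ each of them is at least $e_n$. A $W$-translate of a dominant weight exceeds it by a sum of simple roots. Hence
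$$\mu\cdot y\ge e_n\cdot y\qquad\text{for } y\in\Pi \text{ and } 0\ne\mu\in\Lambda^*\text{ in the orbit of a dominant weight.}\tag{2.1}$$
Each $y\in\Pi$ is a nonnegative combination of fundamental weights, so $\Pi$ lies in the closed positive cone.

Put $\rho(y)=\inf_{e\in We_n}e\cdot y$. For $R\geq 0$, let $\mathcal C_R$ be the part of the open positive cone where $\rho>R$. It is open, convex and $W$-invariant. We have $\rho(y)=e_n\cdot y$ on $\Pi$, and
$$\mathcal C_R\subset W\Pi,\qquad \mathcal C_R+\Pi\subset\mathcal C_R .$$

### 2.3. Looijenga's theorem for $T_{2,3,k+6}$

Let $X^\flat$ be the hypersurface cusp $T_{2,3,k+6}$. Its dual cycle $D^\flat$ is an irreducible nodal curve of square $-k$. Let $V^\flat$ be its Inoue–Hirzebruch surface.

The base $B$ of its semi-universal deformation is smooth of dimension $n$. Let $B^f$ be the locus of fibres with at most rational double points. Its complement is a proper analytic subset. For $t\in B^f$, let $M_t\subset Y_t$ be the minimal resolutions of the local fibre and of the fibre of the deformation of $\bar V^\flat$. Simultaneous resolution lets us treat these like smooth fibres.

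For $H=H_2(M_t,\mathbb Z)$, a marking of $Y_t$ gives an exact sequence
$$0\to\mathbb Z\gamma\to H\to\Lambda\to0,$$
where $\gamma$ is a suitably oriented torus around a node of the resolution cycle. Put
$$\mathcal D_R=\{z\in\operatorname{Hom}(H,\mathbb C):z(\gamma)=1,\ \operatorname{Im}z\in\mathcal C_R\},\qquad\rho(z)=\rho(\operatorname{Im}z).$$
Let $\tilde W$ be generated by the reflections in all lifts to $H$ of roots of $W$. Any splitting of $H$ identifies $\mathcal D_R$ with $\Lambda_{\mathbb R}+i\mathcal C_R$, and $\tilde W$ with $\Lambda\rtimes W$. Call a generator $\Omega$ of the relative dualising sheaf *normalised* if $\int_\gamma\Omega=1$.

**Theorem 2.1** (Looijenga [L81, Ch. III], [L80]). *The monodromy group is $\tilde W$. For a suitable normalised generator and all large $R$, the period map identifies $\mathcal D_R/\tilde W$ with an open subset of $B^f$. These subsets are cofinal with the traces on $B^f$ of the neighbourhoods of $0$. Smooth fibres correspond to points on no mirror of $\tilde W$.*

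Looijenga states this as an isomorphism of $B$ with the germ, at the point stratum, of a partial compactification of the tube over the Tits cone modulo $\tilde W$. Convergence to that point means that all fundamental weights tend to $+\infty$ on the dominant representative of $\operatorname{Im}z$. By (2.1) this is equivalent to $\rho\to\infty$.

## 3. Estimates for periods

**Lemma 3.1.** *Only finitely many $v\in\Lambda^*$ of a given negative square are orthogonal to some vector of $\Pi$ of positive square.*

*Proof.* Choose integral generators $x_a$ of $\Pi$. If $v$ does not change sign on them, it vanishes on a face containing a vector of positive square. It then lies in one of finitely many negative definite lattices.

Otherwise $v\cdot x_a=\alpha>0$ and $v\cdot x_b=-\beta<0$ for some $a,b$. Then $v$ is orthogonal to $y=\beta x_a+\alpha x_b$. The projection of $v$ to the hyperbolic plane $\langle x_a,x_b\rangle$ has square $-y^2/d$, where $d=(x_a\cdot x_b)^2-x_a^2x_b^2$. Therefore
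$$0<2\alpha\beta\,x_a\cdot x_b\le y^2\le d\,|v^2|.$$
So there are finitely many $y$, and each $y^\perp$ is negative definite. ∎

The next lemma is a form of Koecher's principle.

**Lemma 3.2.** *Suppose Theorem 2.1 holds for $\Omega$. Let $\psi$ be a holomorphic function on the total space of the local family. Then*
$$\int_\alpha\psi\Omega=a(z)\,z(\alpha)+v(z)\cdot\alpha\qquad(\alpha\in H),$$
*with $v(z)\in\Lambda_{\mathbb C}$. As $\rho(z)\to\infty$, the function $a(z)$ tends to the value of $\psi$ at the cusp. For $\operatorname{Im}z\in\Pi$ we have $v(z)=O(\exp(-2\pi\rho(z)))$. Both statements are uniform for $\psi$ in a compact family.*

*Proof.* Put $a=\int_\gamma\psi\Omega$. It is holomorphic on $B$, and its value at $0$ is a residue equal to the value of $\psi$ at the cusp. The displayed formula then defines $v$.

By simultaneous resolution, $v$ is holomorphic on some $\mathcal D_{R_0}$. It is $\Lambda$-invariant and $W$-equivariant. So it has a normally convergent expansion
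$$v(z)=\sum_{\mu\in\Lambda^*}v_\mu\exp(2\pi i\,\mu\cdot z),\qquad v_{g\mu}=gv_\mu\quad(g\in W).$$
Since $W$ fixes no nonzero vector, $v_0=0$.

Suppose $v_\mu\neq0$. Put $\mathsf f=3h-e_1-\dots-e_9$. Let $g$ be the product of the reflections in the roots $e_1-e_2$ and $e_1-e_2+\mathsf f$. Then $\|g^{\pm j}\|=O(j^2)$ and
$$g^j\mu=j^2(\mu\cdot\mathsf f)\mathsf f+O(j).$$
Since $\mathsf f\cdot\operatorname{Im}z>0$, convergence of the series forces $\mu\cdot\mathsf f\ge0$. The same holds for every translate of $\mu$.

The orbit $W\mathsf f$ spans $\Lambda_{\mathbb R}$, because the representation is irreducible. The convex cone it generates therefore contains an integral vector $y'$ in the open fundamental chamber. On $W\mu$, pairing with $y'$ takes nonnegative integer values. An element of $W\mu$ minimising this pairing is dominant. So (2.1) applies to $\mu$.

Fix $R_1>R_0$. The polyhedron $\Pi\cap\{\rho\ge R_1\}$ equals $Q+\Pi$ for a compact polytope $Q\subset\mathcal C_{R_0}$. If $\operatorname{Im}z=y_0+y_1$ with $y_0\in Q$ and $y_1\in\Pi$, then (2.1) gives
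$$|v(z)|\le\exp(-2\pi\,e_n\cdot y_1)\sum_\mu|v_\mu|\exp(-2\pi\,\mu\cdot y_0).$$
The sum is bounded on $Q$, uniformly in $\psi$ by Cauchy's estimates. ∎

**Lemma 3.3.** *Theorem 2.1 holds for every normalised generator.*

*Proof.* Write the generator as $\psi\Omega$, with $\Omega$ as in Theorem 2.1. Its period point is $z+v(z)$.

For $0\le\tau\le1$, the map $z\mapsto z+\tau v(z)$ is $\tilde W$-equivariant. We claim that it changes $\rho$ by a bounded amount when $\rho$ is large. We may assume $\operatorname{Im}z=y_0+y_1$ as above. Then $y_0+\tau\operatorname{Im}v\in\mathcal C_0$, which gives the lower bound. Pairing with $e_n$ gives the upper bound.

By Riemann's extension theorem, these maps induce a continuous family of holomorphic maps $\phi_\tau:(B,0)\to(B,0)$. By the claim, $\phi_\tau^{-1}(0)=\{0\}$ on a fixed neighbourhood. The local degree is therefore constant, and $\phi_0=\mathrm{id}$. So $\phi_1$ is an automorphism. Its inverse maps the analytic germ $B\setminus B^f$ into itself, hence onto itself. ∎

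## 4. Cusps as genus one fibrations

Let $\Delta=\{|w|\le r\}$ be a small disc. Objects over $\Delta$ or $\partial\Delta$ are holomorphic in a neighbourhood. All constructions below are compatible with decreasing $r$. Write $\mathbf e(\ell)=\exp(\pm2\pi i\ell)$, with a sign that is fixed in Lemma 6.1.

Let $\mathbb T\to\Delta$ be the minimal regular model of the Tate curve $\mathbb C^*/w^{k\mathbb Z}$, with fibre coordinate $u$. For $c=(c_1,\dots,c_{m-1})$ and $c_0=0$, consider the sections
$$\sigma_j:\ u=w^{\kappa_j}\mathbf e(c_j),\qquad O=\sigma_0 .$$
We allow those $c$ for which the sections are disjoint near $w=0$. They form a connected open subset of $\mathbb C^{m-1}$.

Blow up the $m$ points where the sections meet the central fibre, and contract the strict transform of that fibre. We obtain a fibration $Z(c)\to\Delta$ with one cusp $X(c)$, isomorphic to $X$.

The form $\frac{dw}w\wedge\frac{du}u$ trivialises the dualising sheaf of $Z(c)$. The central fibre is reduced. It consists of the exceptional curves $F_0,\dots,F_{m-1}$, and is singular only at the cusp. The section $\sigma_j$ meets $F_j$. So (F4) gives a map $f^c:\Delta\to U$.

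The Weierstrass model of $(Z(c),O)$ contracts $F_1,\dots,F_{m-1}$. It is
$$E_0:\quad y^2=x^3+a_0x+b_0,\qquad a_0=w^4\mathsf a(w^k),\quad b_0=w^6\mathsf b(w^k),$$
where $\mathsf a,\mathsf b$ are the coefficients of the Tate curve. We have $dx/y=w^{-1}du/u$. The singularity of $E_0$ is $X^\flat$.

Consider pairs $(a,b)$ up to changes of the coordinate $w$ and rescalings $(a,b)\mapsto(\lambda^4a,\lambda^6b)$ by units. The space of first-order deformations of $(a_0,b_0)$ is
$$\mathbb C\{w\}^2/\langle(4a_0,6b_0),(a_0',b_0')\rangle .$$
Its dimension is $\operatorname{ord}(4a_0b_0'-6a_0'b_0)=k+9=n$. It surjects onto the $n$-dimensional Tjurina algebra of $X^\flat$, because $1$ and $x$ generate that algebra over $\mathbb C\{w\}$.

Adding a basis of this space to $(a_0,b_0)$ thus gives a family $E_t$, $t\in B$, which is semi-universal for $X^\flat$. By the versality theorem [Da], it is also versal for pairs $(a,b)$. The relative form of versality follows as usual: write the deviation from the given normal form as a combination of generators of the ideal of the subgerm, and treat those generators as new parameters.

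From now on $\Omega$ is the normalised multiple of $dw\wedge dx/y$ by a function of $t$. By Lemma 3.3, we may use its periods in Theorem 2.1 and Lemma 3.2.

**Definition.** A *fibred deformation* of $Z(c)$ over a germ $T$ consists of holomorphic maps $\pi:T\to B$ and $f:T\times\Delta\to U$ with the following properties: $f_0=f^c$, and the fibration $Z_s$ defined by $f_s$ has Weierstrass model $E_{\pi(s)}$. It induces a deformation of the germ $X(c)$.

**Lemma 4.1.** *Let $\mathcal X$ be a deformation of $X(c)$ over $T$, and let $T_0\subset T$ be a closed subgerm. Every fibred deformation inducing $\mathcal X|_{T_0}$ extends to one inducing $\mathcal X$.*

*Proof.* Extend $w$ to a function on $\mathcal X$. It is a non-zero-divisor on $X(c)$, so $\mathcal X\to T\times(\mathbb C,0)$ is flat. This is a deformation of the singularity of the central curve. By (F4), the given map $T_0\times(\mathbb C,0)\to U$ extends to a classifying map for it. Now put the Weierstrass model in normal form, relative to $T_0$. ∎

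## 5. Comparing the two Inoue–Hirzebruch surfaces

We recall the construction of $V$ by a global spherical shell, due to Kato; see [Dl]. Start with the unit ball in $\mathbb C^2$. Make $m+k$ successive blow-ups, each at the origin of the current chart $(x,y)$. After a blow-up of type $\varepsilon$, pass to the new chart by substituting $xy$ for $y$. After one of type $\varphi$, substitute $xy$ for $x$. The order is
$$\varepsilon_0,\ \ \varphi_1,\dots,\varphi_{\kappa_1},\ \ \varepsilon_1,\ \ \dots,\ \ \varepsilon_{m-1},\ \ \varphi_{\kappa_{m-1}+1},\dots,\varphi_k .$$
Remove a small ball about the origin of the last chart, and glue the two boundary spheres by a dilation. For one of the two directions of numbering $D$ the result is $V$, and we use that direction.

We have $b_1(V)=1$. The total transforms $\varepsilon_j,\varphi_a$ are orthogonal classes of square $-1$. With $\varepsilon_m=\varepsilon_0$ and $\varphi_0=\varphi_k$,
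$$C_a=\varphi_a-\varphi_{a+1}-\sum_{j<m,\ \kappa_j=a}\varepsilon_j,\qquad D_j=\varepsilon_{j-1}-\varepsilon_j-\sum_{\kappa_{j-1}<a\le\kappa_j}\varphi_a .\tag{5.1}$$

Now deform the construction. Fix small, distinct, nonzero $\tau_1,\dots,\tau_{m-1}$, and let $\lambda\in[0,1]$. At step $\varepsilon_j$ with $j\ge1$, blow up $(\lambda\tau_j,0)$ and substitute $(x-\lambda\tau_j)y$ for $y$. Take the removed ball small enough. The cycle $C$ and the form $\frac{dx}x\wedge\frac{dy}y$ persist for all $\lambda$.

At $\lambda=1$, the classes $\varepsilon_1,\dots,\varepsilon_{m-1}$ are disjoint $(-1)$-curves. Contracting them leaves the surface built from the sequence $\varepsilon_0,\varphi_1,\dots,\varphi_k$, with a gluing map that preserves the axes. It has two cycles, so it is an Inoue–Hirzebruch surface [Na]. By (5.1) it is $V^\flat$.

Identify the cusp of $\bar V^\flat$ with that of $E_0$, respecting the numbering of the $C_a$. This is possible after composing with $u\mapsto u^{-1}$ if necessary. Identify their semi-universal deformations accordingly.

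Finally, move the $m-1$ blown-up points of $V^\flat$ along the components $C_{\kappa_j}$ to the positions $\sigma_j\cap C_{\kappa_j}$. Call the resulting surface $V^\sharp$.

The cycle $C$ can be contracted flatly along this whole path of surfaces, because the geometric genus of the singularity is constant [Ri]. We obtain a path from $\bar V$ to $\bar V^\sharp$. The surface $\bar V^\sharp$ is $\bar V^\flat$ with its cusp replaced by the partial resolution $Z(c)\to E_0$. In particular its cusp is $X(c)$. **We identify $X$ with $X(c)$ by a transport isomorphism along this path.**

**Lemma 5.1.** *For every surface $\bar V'$ on the path, the map from $\operatorname{Def}(\bar V')$ to the deformation space of its cusp is smooth.*

*Proof.* It suffices to show that $H^2(\bar V',\Theta)=0$. The dual space is $\operatorname{Hom}(\Theta,\omega)$. Since $\omega^{-1}$ has a nonzero section, this space embeds in the holomorphic $1$-forms on the smooth locus.

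Near the cusp, such a form is a combination of the two logarithmic forms coming from $\mathbb H^2$. By Koecher's principle and $\eta$-invariance, the coefficients vanish along $C$. So the form extends holomorphically to the resolution $V'$. A compact surface with $b_1=1$ has no nonzero holomorphic $1$-form. ∎

## 6. Sections and their periods

For $t$ near $0$, the fibration $E_t$ over the annulus $r/2\le|w|\le r$ is a Tate curve $\mathbb C^*/q^{\mathbb Z}$, with $q$ close to $w^k$. Let $q^{1/k}$ be the root close to $w$. We choose the Milnor ball of $X^\flat$ inside $|w|<r/2$.

The class $\gamma$ is represented by a torus $\{|w|=r,\ |u|=\text{const}\}$. Integrating $\Omega$ over the circles $|u|=\text{const}$ gives a nowhere vanishing holomorphic $1$-form $\theta$ on the annulus, with $\oint\theta=1$. At $t=0$ it is $dw/(2\pi iw)$.

Let $t\in B^f$, let $E$ be the minimal resolution of $E_t$, and put $M=M_t\subset E$. The surface $E_0$ retracts to its cuspidal fibre. By excision, $H_*(E,M)$ is $\mathbb Z$, in degree two. So $H_2(E)=H\oplus\mathbb ZF$, where $F$ is the fibre class.

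A *framed bundle* is a triple $(\mathcal L,\kappa,\ell)$. Here $\mathcal L$ is a line bundle on $E$, $\kappa\in\mathbb Z/k$, and $\ell$ is a holomorphic function near $\partial\Delta$. We require that, over $\partial\Delta$,
$$\mathcal L\cong\mathcal O(\sigma-O)\quad\text{for the section}\quad\sigma:\ u=q^{\kappa/k}\,\mathbf e(\ell).$$
The bundle determines $\kappa$, and it determines $\ell$ up to an integer.

**Lemma 6.1.** *There is an additive map $\operatorname{cl}$ from framed bundles to $H_{\mathbb Q}$, locally constant in families, with the following properties.*

(a) *The image of $\operatorname{cl}(\mathcal L,\kappa,\ell)$ in $\Lambda_{\mathbb Q}$ is the functional $c_1(\mathcal L)|_H\in\Lambda^*$.*

(b) *For every $\psi$ holomorphic on $\Delta$,*
$$\int_{\operatorname{cl}(\mathcal L,\kappa,\ell)}\psi\,\Omega=\oint\psi\,\ell\,\theta .$$

(c) *For every $\delta\in I$ there is a framed bundle with $c_1(\mathcal L)|_H=\delta|_H$ and $\kappa\equiv K\cdot\delta$.*

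(d) *The image $\tilde H$ of $\operatorname{cl}$ is $\tilde W$-invariant, contains $H$, and is an extension $0\to\mathbb Z\gamma\to\tilde H\to\Lambda^*\to0$.*

*Proof.* Near $\partial E$, the bundle $\mathcal L^k$ is the exponential of the class in $H^1(\mathcal O)$ corresponding to $k\ell$. Represent that class by a $(0,1)$-form $\beta$. Then $\mathcal L^k$ is isomorphic there to the trivial smooth bundle with the operator $\bar\partial+2\pi i\beta$.

This trivialisation defines a relative Chern class in $H^2(E,\partial E)=H_2(E)$. Up to homotopy, the trivialisation is unique modulo units on the annulus. These change the class by multiples of $F$. Define $\operatorname{cl}$ to be $1/k$ times its image in $H_2(E)/\mathbb ZF=H$. Additivity, local constancy and (a) are immediate.

For (b), extend $d+2\pi i\beta$ to a connection compatible with the holomorphic structure. Subtract $2\pi i\chi\beta$, where $\chi$ is a cutoff function equal to $1$ near $\partial E$. The new connection is trivial near $\partial E$, and the $(0,2)$-part of its curvature is $-2\pi i\,\bar\partial(\chi\beta)$. By Stokes' theorem the period is
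$$\pm\frac1k\int_{\partial E}\beta\wedge\psi\Omega .$$
By Abel's theorem on the fibres, this equals $\pm\oint\psi\ell\theta$. The sign is universal, and we choose the sign in $\mathbf e$ so that it is $+$.

For (c), change $\delta$ by a multiple of $K$ so that $\kappa=K\cdot\delta$ lies in $[0,k)$. Since $H^2(E,\mathcal O)=0$, there is a bundle $\mathcal L$ of fibre degree zero with $c_1(\mathcal L)|_H=\delta|_H$.

On $V^\flat$, consider the class $\xi=\varepsilon_0-\varphi_1-\dots-\varphi_\kappa$. By (5.1), it has degree $1$ on $C_\kappa$, degree $0$ on the other $C_a$, and degree $-\kappa$ on $D^\flat$. The class $\delta$ also has degree $-\kappa$ on $D^\flat\subset Y_t$. The complement of $M$ in $Y_t$ retracts to $D^\flat$. So $\delta$ and $\xi$ have the same restriction to the link $\partial M$.

The Tate section $\sigma:u=w^\kappa$ has the same degrees on the $C_a$ as $\xi$, so it too has this restriction. Identify $E\setminus M$ smoothly with the complement of the Milnor ball in $E_0$. There the class $c_1(\mathcal L)-[\sigma-O]$ vanishes on the link, so it comes from $H^2(E,M)=\mathbb Z$. It has fibre degree zero, so it vanishes. Over $\partial\Delta$, therefore, $\mathcal L$ differs from the bundle of the section $q^{\kappa/k}$ by an exponential. This gives the framing.

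For (d), note that adding $1$ to $\ell$ adds $\gamma$ to the class, by (a) and (b). Suppose $c_1(\mathcal L)|_H=0$. Then $\mathcal L$ is the exponential of a class in $H^1(E,\mathcal O)$, and for the induced framing $\ell\theta$ is holomorphic on $\Delta$. So that framing has class zero. Together with (c), this gives the exact sequence.

If $\kappa=0$, the construction applies to $\mathcal L$ itself and gives an integral class. Hence $H\subset\tilde H$. Framed bundles extend to nearby fibres because $H^2(\mathcal O)=0$. Hence $\tilde H$ is monodromy invariant. ∎

Fix a splitting $\tilde H=\Lambda^*\oplus\mathbb Z\gamma$, and use it to write $\tilde W=\Lambda\rtimes W$. Then $W$ acts on the first summand. The subgroup $\Lambda$ acts by the maps $x\mapsto x+(\beta\cdot x)\gamma$, $\beta\in\Lambda$.

Let $(\ell\theta)_-$ be the principal part of the Laurent expansion of $\ell\theta$. Applying (b) on the disc of radius $r/2$ gives
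$$(\ell\theta)_-(\zeta)=\frac{d\zeta}{2\pi i}\int_{\operatorname{cl}(\mathcal L,\kappa,\ell)}\frac{\Omega}{\zeta-w}\qquad(|\zeta|>r/2).\tag{6.1}$$
Twisting by exponentials of classes in $H^1(E,\mathcal O)$ changes the regular part of $\ell\theta$ arbitrarily, and does not change $\operatorname{cl}$.

Call a section of $E$ *$j$-close* if over $\partial\Delta$ it is $q^{\kappa_j/k}\mathbf e(\ell)$ with $\ell$ uniformly close to $c_j$. Such a section $\sigma$ gives a framed bundle $\mathcal O(\sigma-O)$, whose class we denote by $\operatorname{cl}\sigma$. The next lemma is an analogue of Shioda's height formula.

**Lemma 6.2.** *Let $i<j$ and $\kappa=\kappa_j-\kappa_i$. If $\sigma$ is $j$-close and $\sigma'$ is $i$-close, then*
$$(\operatorname{cl}\sigma-\operatorname{cl}\sigma')^2=-2-\frac{\kappa(k-\kappa)}k-2\,\sigma\cdot\sigma' .$$

*Proof.* Let $P=\sigma-\sigma'$. Let $P^+$ be its push-off along the vertical vector field dual to $dx/y$. Let $\hat P$ be a rational absolute class lifting the relative class of $P$. Then
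$$P\cdot P^+-\hat P^2=\operatorname{lk}(\partial P,\partial P^+),$$
and the right side depends only on the boundary. We may therefore compute it on $\mathbb T$, using $\sigma_j$ and $\sigma_i$.

On $\mathbb T$ the vector field is $wu\partial_u$. Each section meets its push-off once, so $P\cdot P^+=2$. The class $\hat P$ is supported on the $I_k$ fibre and has square $-\kappa(k-\kappa)/k$. So the linking number is $2+\kappa(k-\kappa)/k$.

On $E$ the vector field has no zero along a section. So $P\cdot P^+=-2\,\sigma\cdot\sigma'$. Finally, $\hat P^2=(\operatorname{cl}\sigma-\operatorname{cl}\sigma')^2$ by Lemma 6.1(a). ∎

## 7. The invariant of a smoothing component

Consider a fibred deformation over an irreducible germ $T$ that smooths $X(c)$. When $Z_s$ is smooth it has trivial canonical bundle, so it is relatively minimal. Hence $\pi(s)\in B^f$, and $Z_s$ is the minimal resolution of $E_{\pi(s)}$. Its $j$-th section is $j$-close. We obtain a tuple
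$$\tilde\delta=(\operatorname{cl}\sigma_1,\dots,\operatorname{cl}\sigma_{m-1})\in\tilde H^{m-1}.$$
The locus of smooth fibres in $T$ is connected, so the $\tilde W$-orbit of $\tilde\delta$ does not depend on $s$.

**Lemma 7.1.** *This orbit depends only on the smoothing component. We call it the* invariant *of the component.*

*Proof.* By Lemma 4.1, there is a fibred deformation over the component itself. After restricting to an arc, it suffices to compare two fibred deformations inducing the same one-parameter smoothing. Pull that smoothing back to $(\mathbb C^2,0)$ by $s_1+s_2$, and place the two fibred deformations on the two axes. Lemma 4.1 extends them to the plane. The locus $s_1+s_2\ne0$ is connected. ∎

For a marked pair $(Y,D)$, let $\delta_j\in\Lambda^*$ be the class of $D_1+\dots+D_j$, for $1\le j<m$. Since $K\cdot(D_1+\dots+D_j)=\kappa_j$, the $\delta_j$ determine the $D_j$.

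**Proposition 7.2.** *The invariant of a component of type $(Y,D)$ is represented by a lift of $(\delta_1,\dots,\delta_{m-1})$.*

*Proof.* For every $\bar V'$ on the path of §5, formula (5.1) defines homology classes $D_j$ away from the cusp. They give classes on any smoothing of $\bar V'$. By Lemma 5.1, the smoothed surface with these classes depends, up to deformation, only on the smoothing component. The same lemma extends a smoothing over a small piece of the path, compatibly with a trivialisation of the family of cusps. So we may compute the $W$-orbit of $(D_j)$ on any smoothing of $\bar V^\sharp$ over the given component.

Choose a fibred deformation over the component. Pull back the deformation of $\bar V^\flat$ by $\pi$, and replace each local fibre by its preimage in $Z_s$. This is a deformation of $\bar V^\sharp$. Its smooth fibres are the marked surfaces $Y_{\pi(s)}$.

Let $M'\subset M=M_{\pi(s)}$ be the Milnor fibre of $X(c)$. By excision,
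$$H^2(M,M')\cong H^2(F_1\cup\dots\cup F_{m-1})=\mathbb Z^{m-1}.$$
Both $\sigma_j$ and $D_1+\dots+D_j$ define classes in this group. The section has degree $1$ on $F_j$ and degree $0$ on the other $F_i$. The curve $F_i$ has class $\varepsilon_i$, and
$$D_1+\dots+D_j=\varepsilon_0-\varepsilon_j-\varphi_1-\dots-\varphi_{\kappa_j},$$
so the second class has the same degrees. The two classes therefore agree on $H$. Since $O$ is disjoint from $M$, Lemma 6.1(a) finishes the proof. ∎

## 8. Constructing a family from an invariant

Take $c$ real, with $1,c_1,\dots,c_{m-1}$ linearly independent over $\mathbb Q$. Let $(Y,D)$ be any marked Looijenga pair with boundary $D$. Let $\tilde\delta\in\tilde H^{m-1}$ be any lift of $(\delta_j)$. Put
$$A=\{z:\ z(\gamma)=1,\ z(\tilde\delta_j)=c_j\text{ for all }j\},\qquad A_R=A\cap\mathcal D_R .$$
The affine space $A$ has dimension $n+1-m$. Since $c$ is real, $A$ contains a real point orthogonal to $D^\perp$, and $\operatorname{Adm}$ fixes that point. Translation by it identifies $\mathcal T_R$ with $A_R$, equivariantly for $\Gamma=D^\perp\rtimes\operatorname{Adm}$. By (F5), $\Gamma$ is the stabiliser of $\tilde\delta$ in $\tilde W$.

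The convex set $A_R$ is nonempty. Indeed, add a positive rational combination of the $D_j$ to an ample class, so as to obtain a nef and big class orthogonal to every $D_j$. It is positive on all other curves. An exceptional class is effective, and it is not supported on $D$ because $K\cdot D_j\ge0$. So the class we constructed lies in $\mathcal C_0$.

**Proposition 8.1.** *There is a normal germ $\Sigma$ with a finite map $\pi:\Sigma\to B$, such that $\pi^{-1}(B^f)$ is dense and is the germ of $A_R/\Gamma$ as $R\to\infty$.*

*Proof.* A class in $H_{\mathbb Q}$ that is constant on $A$ is a rational combination of $\gamma$ and the $\tilde\delta_j$. By the choice of $c$, it is determined by its value on $A$. Hence $A$ lies in no mirror, and the stabiliser of $A$ in $\tilde W$ is exactly $\Gamma$.

Lemma 3.1 gives the following finiteness statement.

$(*)$ *As $g$ ranges over the elements of $\tilde W$ for which $gA_R$ meets $\{\operatorname{Im}z\in\Pi\}$, the tuple $(g\delta_j)$ takes finitely many values.*

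Each such tuple has finitely many lifts modulo $\Lambda$. So the spaces $gA$ in $(*)$ give finitely many translated subtori of $\Lambda_{\mathbb C}/\Lambda$.

It follows that the translates of $A$ are locally finite in $\mathcal D_R$. The map $A_R/\Gamma\to\mathcal D_R/\tilde W$ is therefore finite and generically injective. Its image $J$ is a closed analytic subset of $B^f$ near $0$, with normalisation $A_R/\Gamma$.

We show that $J$ has finite volume. Let $R>R_0\gg0$. The set
$$\{z:\operatorname{Im}z\in\Pi,\ \rho(z)\ge R\}/\Lambda$$
is relatively compact in the affine toric variety of $\Pi$. Slightly relaxing its defining inequalities gives a neighbourhood of its closure which meets the torus inside $\mathcal D_{R_0}/\Lambda$. The coordinates of $B$ are bounded there, so they extend holomorphically to that neighbourhood. Thus $J$ is covered by holomorphic images of relatively compact pieces of finitely many algebraic varieties, namely the closures of the translated subtori. So it has finite volume.

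By Bishop's theorem [Bi], a pure-dimensional analytic set of finite volume in the complement of an analytic set has analytic closure. So $\bar J$ is analytic in $B$. It is irreducible at $0$, because every $A_R$ is connected. Let $\Sigma$ be its normalisation. ∎

By normality, $\mathcal O_{\Sigma,0}$ is the ring in Theorem B.

**Proposition 8.2.** *There is a fibred deformation $f^\Sigma$ over $\Sigma$ that smooths $X(c)$ and has invariant $\tilde\delta$. For $z\in A_R$, its sections are given over $\partial\Delta$ by $q^{\kappa_j/k}\mathbf e(\ell_j)$, where*
$$\ell_j(z,\zeta)\,\theta(\zeta)=\frac{d\zeta}{2\pi i}\int_{\tilde\delta_j}\frac{\Omega}{\zeta-w}.\tag{8.1}$$

*Proof.* Formula (8.1) defines holomorphic $\Gamma$-invariant functions $\ell_j$. We claim that $\ell_j\to c_j$ uniformly on $A_R\times\partial\Delta$ as $R\to\infty$.

Choose $g\in\tilde W$ with $\operatorname{Im}gz\in\Pi$. Apply Lemma 3.2 with $\psi=1/(\zeta-w)$. The integral in (8.1) equals
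$$a\,c_j+v(gz)\cdot g\delta_j .$$
Here $a\to1/\zeta$ and $v(gz)\to0$, while $g\delta_j$ stays in a finite set by $(*)$. Since $\theta\to d\zeta/(2\pi i\zeta)$, the claim follows.

Now let $z\in A_R$ lie on no mirror. Then $E=E_{\pi(z)}$ is smooth and has irreducible fibres. Choose framed bundles with classes $\tilde\delta_j$. By Lemma 6.1(c), their indices are the $\kappa_j$. Twist them so that $\ell\theta$ has no regular part. By (6.1), their boundary functions are then the $\ell_j$ of (8.1).

Because the fibres are irreducible, each of these bundles is $\mathcal O(\sigma_j-O)$ for a section $\sigma_j$. This section is $j$-close by the claim. Put $\sigma_0=O$ and $\delta_0=0$.

Let $i<j$ and $\kappa=\kappa_j-\kappa_i$. The chain $D_{i+1}+\dots+D_j$ has square $-2-\kappa$ and canonical degree $\kappa$. Projecting to $K^\perp$ gives
$$(\delta_j-\delta_i)^2=-2-\kappa+\frac{\kappa^2}k=-2-\frac{\kappa(k-\kappa)}k .$$
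Lemma 6.2 now gives $\sigma_i\cdot\sigma_j=0$. So the sections are disjoint, and they define a map $f_z:\Delta\to U$.

Embed the affine scheme $U$ in an affine space. Over $\partial\Delta$, the map $f_z$ is defined for all $z\in A_R$, is holomorphic in $z$, and tends uniformly to $f^c$. Cauchy's formula and the maximum principle give the same statements over $\Delta$. For $z$ on a mirror, the values lie in $U$ by continuity.

The resulting map is bounded and $\Gamma$-invariant. By normality it extends to $\Sigma\times\Delta$, with value $f^c$ at the origin. Its general fibre is the smooth surface $E_{\pi(z)}$, and its invariant is $\tilde\delta$. ∎

## 9. Proofs of the theorems

Let $S$ be a smoothing component, with normalisation $\nu:\tilde S\to S$ and invariant $\tilde\delta$. By Proposition 7.2, the construction of §8 applies to $\tilde\delta$.

### Step 1. The family over $\tilde S$ is induced from $\Sigma$

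For $c'$ near $c$, the cusps $X(c')$ form a trivial family, by (F2). Lemma 4.1 therefore gives a fibred deformation over $\tilde S\times(\mathbb C^{m-1},c)$ with two properties. It restricts to $Z(c')$ at $(0,c')$, and it induces the deformation of $X$ pulled back from $\tilde S$.

Let $\ell_j(s,c',w)$ be the boundary functions of its sections. The holomorphic functions $\oint\ell_j\theta$ equal $c'_j$ when $s=0$. By the implicit function theorem we can solve $\oint\ell_j\theta=c_j$ for $c'=c'(s)$. Restrict the fibred deformation to this graph, which is a copy of $\tilde S$.

By Lemma 6.1(b), the period point of each smooth fibre now satisfies $z(\tilde\delta_j)=c_j$. This gives a bounded holomorphic map from the locus of smooth fibres to $A_R/\Gamma\subset\Sigma$. By normality it extends to $\Phi:\tilde S\to\Sigma$.

The regular part of $\ell_j\theta$ is holomorphic on $\tilde S\times\Delta$ and vanishes at $s=0$. Remove it by flowing $\sigma_j$ along the vertical vector field dual to $dx/y$. The required time is a small holomorphic function of $(s,w)$, and the section lies in the smooth locus of the fibres, so the flow is defined. This changes neither the surfaces $Z_s$ nor the classes of the sections.

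By (6.1) and (8.1), we now have $f_s=f^\Sigma_{\Phi(s)}$ over $\partial\Delta$, and hence over $\Delta$. So the deformation of $X$ over $\tilde S$ is the pullback by $\Phi$ of the one over $\Sigma$.

In particular, $S$ is the component determined by $f^\Sigma$. Thus **a smoothing component is determined by its invariant.**

### Step 2. The map $\Phi$ is an isomorphism

Let $\chi:\Sigma\to S$ classify the deformation over $\Sigma$. Then $\chi\Phi$ and $\nu$ classify the same deformation.

On $\tilde S\times\tilde S$, consider the family pulled back from the second factor. The diagonal and $\{0\}\times\tilde S$ meet only in the reduced origin. So (F1) gives a classifying map $\beta$ with
$$\beta(0,s)=\nu(s),\qquad\beta(s,s)=\chi\Phi(s).$$
By (F2), $\beta(s,0)=0$. The source of $\beta$ is normal and irreducible, and its image contains $S$. Hence $\beta$ maps onto $S$ and lifts to $\tilde\beta:\tilde S\times\tilde S\to\tilde S$.

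We have $\tilde\beta(0,s)=s$ and $\tilde\beta(s,0)=0$. So the map $\alpha(s)=\tilde\beta(s,s)$ is the identity on the Zariski tangent space. It is therefore an automorphism of $\tilde S$.

Since $\chi\Phi=\nu\alpha$, the map $\chi$ is dominant. It lifts to $\tilde\chi:\Sigma\to\tilde S$ with $\tilde\chi\Phi=\alpha$. So $\Phi$ is a closed embedding. Both germs are reduced and irreducible, and both have dimension $n+1-m$ by (F3). Hence $\Phi$ is an isomorphism.

The map $Z_s\to E_{\pi(s)}$ is crepant and birational. So $Z_s$ has at most rational double points exactly when $\pi(s)\in B^f$. Together with Proposition 8.1, this proves **Theorem B**. ∎

### Step 3. Counting components

Combine (F5), Propositions 7.2 and 8.2, and Step 1. The components of type $(Y,D)$ correspond bijectively to the lifts
$$(\delta_j+N_j\gamma)_{1\le j<m},\qquad (N_j)\in\mathbb Z^{m-1},$$
modulo the stabiliser $\Lambda\rtimes\operatorname{Adm}$ of $(\delta_j)$. The group $\operatorname{Adm}$ fixes every lift. So the set of orbits is
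$$\operatorname{coker}\big(\Lambda\to\mathbb Z^{m-1},\ x\mapsto(x\cdot\delta_j)\big).$$
The map $x\mapsto x\cdot K$ from $I$ to $\mathbb Z$ is surjective, with kernel $\Lambda$. Hence this cokernel is isomorphic to
$$\operatorname{coker}\big(H_2(Y,\mathbb Z)\to\mathbb Z^m,\ x\mapsto(x\cdot D_j)\big)=H_1(Y\setminus D,\mathbb Z).$$
This is the count in Theorem A.

### Step 4. Transitivity

The invariant of §7 is defined for every allowed $c$. Local trivialisations of the family $X(c)$ preserve it, by the fibred deformation over $\tilde S\times(\mathbb C^{m-1},c)$ used in Step 1. So transport isomorphisms preserve it.

Join $c$ to $c+(N_j)$ by a path of allowed values. The two end fibrations are the same, but their framings differ by the integers $N_j$. Transport thus gives an automorphism $\phi$ of $X$ that changes invariants by $(-N_j\gamma)$. By Step 3, such automorphisms act transitively on the components of each type. Each of them preserves every $C_a$ and the orientation of $C$.

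It remains to show that such a $\phi$ acts on components as an element of $G$ does. The universal cover of a neighbourhood of $C$ is a neighbourhood of an infinite chain of curves in a toric surface. Lift $\phi$ so that it preserves each curve of the chain. The lift commutes with $\eta$.

At each node, the differential of the lift is given by an element of $N\otimes\mathbb C^*$. An automorphism of a line bundle on $\mathbb P^1$ that preserves the fibres over $0$ and $\infty$ is toric. Applying this to the normal bundles shows that adjacent nodes give the same element $g$. Commutation with $\eta$ gives $g\in G$.

The automorphism $g^{-1}\phi$ acts trivially on $\mathcal O_C(-jC)$ for all $j\geq0$. It is therefore pro-unipotent on $\hat{\mathcal O}_X$, and has formal roots of every order. Formal automorphisms act on the finite set of irreducible components of $\operatorname{Def}(X)$, since these are the components of the formal semi-universal base. An element with roots of every order acts trivially on a finite set. So $\phi$ acts as $g$.

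Finally, $G$ acts on $(\bar V,D)$ and preserves each $D_j$, so it preserves types. This proves **Theorem A**. ∎
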